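\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,times,booktabs}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Dirichlet eigenvalues with given diameter or perimeter]{On higher Dirichlet eigenvalues of domains with given diameter or perimeter.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ball has the smallest second Dirichlet eigenvalue among all domains of given diameter, as conjectured in the plane by Bucur, Buttazzo and Henrot. In dimension $d$ the ball minimizes each of the first $d(d+3)/2$ eigenvalues. In the plane we obtain eleven eigenvalues, the last of which is $\lambda_{17}$. We also prove that the disk minimizes the third eigenvalue among planar domains of given perimeter.

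On the other hand, the conjecture of Laugesen and Siudeja that the disk minimizes every eigenvalue sum for given diameter fails for the sum of $25$ eigenvalues. The diameter bounds extend to the fractional Laplacian and to vibrating and buckling plates.
\end{abstract}

\maketitle

\section{Introduction}
The Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\dots$ of a domain are the squared frequencies of a drum of that shape. Large drums sound low, so one can ask which drum of a given size has the lowest $k$-th tone. For the fundamental tone the answer is the round one, by the Faber-Krahn inequality. It does not matter whether size means area, perimeter or diameter.

Overtones are much harder. Their eigenfunctions change sign, and symmetrization destroys the orthogonality that defines them. For given area one can symmetrize the two nodal domains of the second eigenfunction separately, and the minimizer of $\lambda_2$ turns out to be a pair of disks \cite{H06}. But a pair of disks has a large diameter and a large perimeter. Is the round drum the best one for an overtone when the diameter or the perimeter is prescribed?

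Let $\Omega\subset\R^d$, $d\ge2$, be a bounded open set with diameter $D$. We assume neither connectedness nor regularity. Write $j_{\nu,m}$ for the $m$-th positive zero of the Bessel function $J_\nu$, and put
\begin{align*}
  \gamma_n=j_{n+d/2-1,1}^2,\qquad N_n=\binom{n+d-1}{d},\qquad n=0,1,2,\dots
\end{align*}
The number $\gamma_n$ is the lowest eigenvalue of the unit ball with angular degree $n$, while $N_n$ is the dimension of the space of polynomials of degree less than $n$.

\begin{theorem}\label{thm:diam}
  For every $n\ge0$
  \begin{align}\label{eq:main}
    \lambda_k(\Omega)D^2\ge4\gamma_n\qquad\text{whenever }k>N_n,
  \end{align}
  and equality is possible only if the convex hull of $\Omega$ is a ball.

  In particular the ball minimizes $\lambda_kD^2$ in each of the following cases:
  \begin{itemize}
    \item $d\ge2$ and $1\le k\le d(d+3)/2$,
    \item $d=2$ and $k\in\{1,2,3,4,5,7,8,11,12,16,17\}$,
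    \item $d=3$ and $1\le k\le9$, or $11\le k\le17$, or $21\le k\le29$.
  \end{itemize}
  In these cases it is the only convex minimizer.
\end{theorem}

The convex hull cannot be omitted from the equality statement, since cutting a disk along a diameter does not change $\lambda_2$.

The case $d=k=2$ was conjectured by Bucur, Buttazzo and Henrot \cite{BBH09}. Laugesen and Siudeja \cite{LS11} proved that the equilateral triangle minimizes $\lambda_2D^2$, $\lambda_3D^2$ and all eigenvalue sums among triangles, and proposed the disk as the minimizer among general domains. Much has since been learned about triangles, see e.g. \cite{S16,CGY26,ELM26}. For general domains the closest result known to us is local. Bogosel, Henrot and Lucardesi \cite{BHL18} showed that the disk is a weak local minimizer of $\lambda_kD^2$ for exactly seventeen indices, and is not a minimizer for any other. Their list consists of our eleven indices and
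\begin{align}\label{eq:six}
  27,\ 33,\ 34,\ 41,\ 42,\ 50.
\end{align}
Together with their result, Theorem \ref{thm:diam} therefore decides whether the disk is a global minimizer for every $k$ outside \eqref{eq:six}. We leave these six cases open.

A planar set of diameter $D$ has a convex hull of perimeter at most $\pi D$, hence a perimeter constraint is more demanding. The disk does not minimize $\lambda_2$ under this constraint \cite{BBH09}. However, it reappears for the third eigenvalue.

\begin{theorem}\label{thm:per}
  If the convex hull of a bounded open set $\Omega\subset\R^2$ has perimeter $P$, then
  \begin{align*}
    \lambda_3(\Omega)P^2\ge4\pi^2j_{1,1}^2.
  \end{align*}
  Equality holds for disks, and is possible only if the convex hull of $\Omega$ is a disk.
\end{theorem}

The inequality remains true if $P$ is the length of the boundary of $\Omega$ (see Remark \ref{rem:length}). Minimizers of $\lambda_k$ with given perimeter exist by De Philippis and Velichkov \cite{DV14}, and the disk was found numerically for $k=3$ by Antunes and Freitas \cite{AF16} and Bogosel and Oudet \cite{BO16}. Theorem \ref{thm:per} would also follow from the well known conjecture that the disk minimizes $\lambda_3$ for given area \cite{WK94,H06}. We do not prove that conjecture.

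Eigenvalue sums usually behave better than individual eigenvalues. Surprisingly, the result of \cite{LS11} about sums on triangles does not have the expected analogue for general domains.

\begin{theorem}\label{thm:sums}
  Among bounded planar domains, the disk minimizes $(\lambda_1+\dots+\lambda_m)D^2$ for $m\le5$. For $m=25$ it is not even a local minimizer among smooth convex domains.
\end{theorem}

Our proof of \eqref{eq:main} uses only the rotational symmetry of the operator, so it applies well beyond membranes. For $\alpha>\beta\ge0$ define
\begin{align*}
  \lambda_k^{\alpha,\beta}(\Omega)=\inf_{\substack{E\subset C_c^\infty(\Omega)\\ \dim E=k}}\ \max_{u\in E\setminus\{0\}}\frac{\int|\xi|^{2\alpha}|\hat u|^2\,d\xi}{\int|\xi|^{2\beta}|\hat u|^2\,d\xi}.
\end{align*}
For $\beta=0$ and $\alpha<1$ these are the eigenvalues of the fractional Laplacian, i.e. of a stable process killed on leaving $\Omega$. The choices $(\alpha,\beta)=(2,0)$ and $(2,1)$ give the vibrating and the buckling clamped plate.

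\begin{corollary}\label{cor:ops}
  For all $\alpha>\beta\ge0$, $d\ge2$ and $1\le k\le d(d+3)/2$, the ball minimizes $\lambda_k^{\alpha,\beta}$ among bounded open subsets of $\R^d$ with given diameter.
\end{corollary}

For plates, the case $k=1$ is the diameter version, in every dimension, of the conjectures of Rayleigh and of P\'olya and Szeg\H o (see \cite{H06}).

We use no symmetrization. Instead we follow the philosophy of the unknown trial function method of Laugesen and Siudeja \cite{LS11}, which was also used in \cite{S16} to order mixed eigenvalues of right triangles and the modes of rhombi. There an eigenfunction of an arbitrary triangle is moved to a model triangle by a linear map. We move it to a ball, one direction at a time, by restricting its Fourier transform to a line through the origin. This restriction sees the width of $\Omega$ in the given direction, and the order of vanishing at the origin becomes the angular degree on the ball. Passing between radial band-limited functions and even entire functions of one variable is a familiar device in extremal problems of Fourier analysis, see Holt and Vaaler \cite{HV96}, Gorbachev, Ivanov and Tikhonov \cite{GIT20}, and Carneiro et al. \cite{C23}. The one-dimensional inequalities implicit in our argument belong to that theory. We are not aware of their earlier use for higher eigenvalues of general domains.

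\section{Variational approach and auxiliary results}\label{sec:aux}
Functions in $H_0^1(\Omega)$ are extended by zero to $\R^d$, and may be complex valued. We write
\begin{align*}
  R[u]=\frac{\int|\nabla u|^2}{\int|u|^2},\qquad \hat u(\xi)=\int e^{-ix\cdot\xi}u(x)\,dx.
\end{align*}
Given $k-1$ linear conditions, some nonzero combination $u$ of the first $k$ eigenfunctions satisfies all of them, and $R[u]\le\lambda_k$. All our lower bounds come from a suitable choice of the conditions.

For $\theta$ in the unit sphere $S^{d-1}$, let $[c(\theta)-r(\theta),c(\theta)+r(\theta)]$ be the smallest closed interval containing $\{x\cdot\theta:x\in\Omega\}$. The functions $c$ and $r$ are continuous, $c+r$ is the support function of the convex hull of $\Omega$, and
\begin{align*}
  0<r(\theta)\le\max r=D/2.
\end{align*}

Let $B_r$ be the ball of radius $r$ centered at the origin. For each $\ell\ge0$ fix a real harmonic polynomial $P_\ell$, homogeneous of degree $\ell$, with $\int_{S^{d-1}}P_\ell^2=1$. We say that a function \emph{has degree $\ell$} if it equals $P_\ell(x)g(|x|)$ for some $g$. The Fourier transform and its inverse preserve this property \cite[Chapter IV]{SW71}. Functions of different degrees are orthogonal in $L^2$, and so are their gradients. Separation of variables gives
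\begin{align}\label{eq:sector}
  R[v]\ge\gamma_\ell/r^2\qquad\text{for nonzero }v\in H_0^1(B_r)\text{ of degree }\ell.
\end{align}
Equality holds only for multiples of a single function, whose radial factor $g$ is positive on $(0,r)$. The sequence $\gamma_\ell$ is strictly increasing.

The following lemma is our main tool.

\begin{lemma}\label{lem:slice}
  Let $u\in H_0^1(\Omega)$ be nonzero and orthogonal to all polynomials of degree less than $n$. For each $\theta\in S^{d-1}$ there are even entire functions $G_\theta$, $H_\theta$ such that
  \begin{align}\label{eq:split}
    e^{ic(\theta)t}\,\hat u(t\theta)=t^nG_\theta(t)+t^{n+1}H_\theta(t).
  \end{align}
  Define $v_\theta$ by
  \begin{align}\label{eq:v}
    \hat v_\theta(\xi)=P_n(\xi)G_\theta(|\xi|)+P_{n+1}(\xi)H_\theta(|\xi|).
  \end{align}
  Then for every measurable $\phi\ge0$
  \begin{align}\label{eq:average}
    \int_{\R^d}\phi(|\xi|)|\hat u|^2\,d\xi=\int_{S^{d-1}}\int_{\R^d}\phi(|\xi|)|\hat v_\theta|^2\,d\xi\,d\theta.
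  \end{align}
  For almost every $\theta$, the function $v_\theta$ is a nonzero element of $H_0^1(B_{r(\theta)})$, and is the sum of functions of degrees $n$ and $n+1$ from that space.
\end{lemma}
\begin{proof}
  Fix $\theta$, and write $c=c(\theta)$, $r=r(\theta)$. The left side of \eqref{eq:split} is the entire function
  \begin{align*}
    F(t)=\int_\Omega e^{-it(x\cdot\theta-c)}u(x)\,dx,\qquad |F(t)|\le\|u\|_{L^1}e^{r|\im t|}.
  \end{align*}
  Its $m$-th derivative at $0$ is the integral of $u$ against a polynomial of degree $m$. Hence $F(t)/t^n$ is entire. Let $G_\theta(t)$ be its even part, and $tH_\theta(t)$ its odd part. This gives \eqref{eq:split}, and both $G_\theta$ and $H_\theta$ are bounded by a multiple of $e^{r|\im t|}$.

  Since $G_\theta$ is even, $G_\theta(\sqrt{\zeta\cdot\zeta})$ is an entire function of $\zeta=\xi+i\eta\in\mathbb C^d$, where $\zeta\cdot\zeta=\sum\zeta_i^2$. Furthermore
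  \begin{align*}
    2\big(\im\sqrt{\zeta\cdot\zeta}\big)^2=|\zeta\cdot\zeta|-\operatorname{Re}(\zeta\cdot\zeta)\le(|\xi|^2+|\eta|^2)-(|\xi|^2-|\eta|^2)=2|\eta|^2.
  \end{align*}
  The same applies to $H_\theta$. Therefore each term in \eqref{eq:v} extends to an entire function bounded by $C(1+|\zeta|)^{n+1}e^{r|\eta|}$. By the Paley-Wiener-Schwartz theorem, each term is the Fourier transform of a distribution supported in $\overline{B_r}$.

  The polynomials $P_n$ and $P_{n+1}$ are orthonormal on the sphere. Hence
  \begin{align*}
    \int_{\R^d}\phi(|\xi|)|\hat v_\theta|^2\,d\xi&=\int_0^\infty\phi(t)\big(|t^nG_\theta(t)|^2+|t^{n+1}H_\theta(t)|^2\big)t^{d-1}\,dt\\
    &=\frac12\int_0^\infty\phi(t)\big(|\hat u(t\theta)|^2+|\hat u(-t\theta)|^2\big)t^{d-1}\,dt.
  \end{align*}
  Integration over $\theta$ gives \eqref{eq:average}.

  Taking $\phi(t)=1+t^2$ we see that both parts of $v_\theta$ are in $H^1(\R^d)$ for almost every $\theta$. They vanish outside $\overline{B_r}$, so they belong to $H_0^1(B_r)$. Finally, $v_\theta=0$ only if every homogeneous term in the Taylor series of $\hat u$ vanishes at $\theta$. One of these terms is a nonzero polynomial, so such $\theta$ form a null set.
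\end{proof}

Table \ref{tab:disk} lists the first $25$ eigenvalues of the unit disk. The next one is $j_{7,1}^2=122.907\ldots$, see \cite[Table 9.5]{AS64}. The last column will be needed only in Section \ref{sec:sums}.

\begin{table}[t]
  \begin{tabular}{ccrr}
    \toprule
    $k$ & $(\ell,m)$ & $\lambda_k=j_{\ell,m}^2$ & $\delta$\\
    \midrule
    $1$ & $(0,1)$ & $5.783$ & $3.6$\\
    $2,3$ & $(1,1)$ & $14.682$ & $2.6$\\
    $4,5$ & $(2,1)$ & $26.375$ & $3.3$\\
    $6$ & $(0,2)$ & $30.471$ & $-0.4$\\
    $7,8$ & $(3,1)$ & $40.706$ & $4.3$\\
    $9,10$ & $(1,2)$ & $49.218$ & $-1.0$\\
    $11,12$ & $(4,1)$ & $57.583$ & $5.9$\\
    $13,14$ & $(2,2)$ & $70.850$ & $-3.2$\\
    $15$ & $(0,3)$ & $74.887$ & $-0.1$\\
    $16,17$ & $(5,1)$ & $76.939$ & $8.9$\\
    $18,19$ & $(3,2)$ & $95.278$ & $-10.4$\\
    $20,21$ & $(6,1)$ & $98.726$ & $16.9$\\
    $22,23$ & $(1,3)$ & $103.499$ & $-0.3$\\
    $24,25$ & $(4,2)$ & $122.428$ & $-123.2$\\
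    \bottomrule
  \end{tabular}
  \medskip
  \caption{Eigenvalues of the unit disk and the coefficients \eqref{eq:delta}, rounded.}
  \label{tab:disk}
\end{table}

For the perimeter problem we need one inequality for Bessel functions.

\begin{lemma}\label{lem:bessel}
  Let $j=j_{1,1}$. There is a constant $C>0$ such that
  \begin{align*}
    \frac{J_1(jr)}{r^4J_3(jr)}\ge C(1-r)\qquad\text{for }0<r\le j_{2,1}/j,
  \end{align*}
  with equality only at $r=1$.
\end{lemma}
\begin{proof}
  Let $z_i=j_{3,i}$. We use the recurrence $J_{\nu-1}+J_{\nu+1}=2\nu J_\nu/x$ and the expansion $J_4(x)/J_3(x)=\sum_i2x/(z_i^2-x^2)$ from \cite[\S15.41]{W44}. They give
  \begin{align*}
    \frac{J_1(x)}{J_3(x)}=\frac{24}{x^2}-1-\sum_i\frac{8}{z_i^2-x^2}.
  \end{align*}
  Subtract the value at $x=j$, which is zero, to get
  \begin{gather*}
    \frac{J_1(x)}{x^4J_3(x)}=(j-x)\psi(x),\\
    \psi(x)=\frac{j+x}{x}\left(\frac{24}{j^2x^5}+\sum_i\frac{8}{(z_i^2-j^2)\,p_i(x)}\right),\qquad p_i(x)=x^3(z_i^2-x^2).
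  \end{gather*}
  All terms of $\psi$ are positive on $(0,j_{2,1}]$. The function $p_i$ increases up to the point $z_i\sqrt{3/5}>j$, and then decreases. Using $z_i^2>40$ and Table \ref{tab:disk} we also find
  \begin{align*}
    \frac{p_i(j_{2,1})}{p_i(j)}=\Big(\frac{j_{2,1}}{j}\Big)^3\,\frac{z_i^2-j_{2,1}^2}{z_i^2-j^2}>2\cdot\frac12=1.
  \end{align*}
  Hence $p_i(x)-p_i(j)$ has the sign of $x-j$ on $(0,j_{2,1}]$. The factors $(j+x)/x$ and $x^{-5}$ are decreasing, so $\psi(x)-\psi(j)$ has the sign of $j-x$. Therefore $(j-x)\psi(x)>(j-x)\psi(j)$ for $x\ne j$. Now put $x=jr$.
\end{proof}

\section{Inequalities for eigenvalues of the Laplacian}\label{sec:proofs}
The first two subsections prove Theorem \ref{thm:diam}, the next two prove Theorem \ref{thm:per}, and the last one proves Theorem \ref{thm:sums}.

\subsection{For given diameter: $\lambda_kD^2\ge4\gamma_n$. Vanishing moments and unknown trial functions.}\label{sec:diam}
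Let $u\in H_0^1(\Omega)$ be nonzero and orthogonal to polynomials of degree less than $n$. Apply \eqref{eq:sector} to both parts of the function $v_\theta$ from Lemma \ref{lem:slice}. Since $\gamma_{n+1}>\gamma_n$,
\begin{align}\label{eq:each}
  \int|\nabla v_\theta|^2\ge\frac{\gamma_n}{r(\theta)^2}\int|v_\theta|^2\ge\frac{4\gamma_n}{D^2}\int|v_\theta|^2
\end{align}
for almost every $\theta$. Integrate over $\theta$, and use \eqref{eq:average} with $\phi(t)=t^2$ and $\phi(t)=1$. We obtain
\begin{align}\label{eq:moment}
  R[u]\ge4\gamma_n/D^2.
\end{align}
We imposed $N_n$ linear conditions on $u$. If $k>N_n$, they can be met by a combination of the first $k$ eigenfunctions, and \eqref{eq:main} follows.

Let $M_n$ be the number of eigenvalues of the unit ball that do not exceed $\gamma_n$. For $N_n<k\le M_n$ the ball satisfies $\lambda_kD^2\le4\gamma_n$, hence it is a minimizer. Counting spherical harmonics of degrees $0$, $1$ and $2$ gives
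\begin{align*}
  M_0\ge1=N_1,\qquad M_1\ge d+1=N_2,\qquad M_2\ge d(d+3)/2.
\end{align*}
Since $N_0=0$, this covers all $k\le d(d+3)/2$.

In the plane $N_3=6$, $N_4=10$ and $N_5=15$, while Table \ref{tab:disk} shows that $M_3=8$, $M_4=12$ and $M_5=17$. In dimension three $N_3=10$ and $N_4=20$. The inequalities
\begin{align*}
  j_{1/2,2}=2\pi<j_{7/2,1}=6.98\ldots,\qquad j_{3/2,2}=7.72\ldots<j_{9/2,1}=8.18\ldots
\end{align*}
give $M_3\ge16+1=17$ and $M_4\ge25+1+3=29$. This accounts for all indices listed in Theorem \ref{thm:diam}.

\subsection{Equality forces a round convex hull. Divisibility of Taylor polynomials.}\label{sec:equality}
Suppose equality holds in \eqref{eq:main}. The combination $u$ chosen above then gives equality in \eqref{eq:moment}. Hence both inequalities in \eqref{eq:each} are equalities for almost every $\theta$. As $v_\theta\ne0$, we get $r(\theta)=D/2$ almost everywhere, and by continuity everywhere. We also get $H_\theta=0$, and $v_\theta$ is a multiple of the minimizer $w$ of \eqref{eq:sector} on $B_{D/2}$ with $\ell=n$.

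Therefore $G_\theta=a(\theta)G$ for almost every $\theta$, where $G$ is the even entire function given by $\hat w(\xi)=P_n(\xi)G(|\xi|)$. The radial factor of $w$ is positive, so $\int wP_n\ne0$. Thus $\hat w$ has a nonzero derivative of order $n$ at the origin, and $G(0)\ne0$.

The function $\hat u(\xi)/G(|\xi|)$ is now analytic near the origin. Let $q_m$ be the homogeneous part of degree $m$ of its Taylor series. By \eqref{eq:split}, for almost every $\theta$ and small $t$,
\begin{align*}
  \sum_mq_m(\theta)t^m=a(\theta)\,t^ne^{-ic(\theta)t}.
\end{align*}
Hence $q_n=a$ almost everywhere on the sphere, $q_n$ is not the zero polynomial, and
\begin{align}\label{eq:taylor}
  m!\,q_{n+m}(\theta)=q_n(\theta)\,(-ic(\theta))^m,\qquad m\ge1.
\end{align}
This holds for all $\theta$ by continuity. Consequently
\begin{align*}
  q_{n+1}^m=m!\,q_n^{m-1}q_{n+m}
\end{align*}
on the sphere, and by homogeneity as an identity of polynomials.

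We see that $q_n^{m-1}$ divides $q_{n+1}^m$ for every $m$. Compare the multiplicities of an irreducible factor and let $m\to\infty$ to conclude that $q_n$ divides $q_{n+1}$. The quotient is linear, so \eqref{eq:taylor} with $m=1$ shows that $c(\theta)=x_0\cdot\theta$ for some $x_0\in\R^d$. The convex hull of $\Omega$ has support function $x_0\cdot\theta+D/2$, hence it is a ball. This completes the proof of Theorem \ref{thm:diam}.

\subsection{For short planar domains: $\lambda_3P^2\ge4\pi^2j_{1,1}^2$. Averaging over directions.}\label{sec:short}
Let $d=2$ and $j=j_{1,1}$, and rescale so that $P=2\pi$. We need to show that $\lambda_3\ge j^2$. By Cauchy's perimeter formula
\begin{align}\label{eq:cauchy}
  \int_{S^1}(1-r(\theta))\,d\theta=0.
\end{align}
In this subsection we assume that $D\le2j_{2,1}/j$, so that $jr(\theta)\le j_{2,1}$ for all $\theta$. Take $P_1(x)=x_1/\sqrt\pi$ and put
\begin{align*}
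  Q[v]=\int|\nabla v|^2-j^2\int|v|^2.
\end{align*}
Directions with $r(\theta)>1$ may contribute negatively to $Q$. The next lemma controls both this loss and the gain from the other directions.

\begin{lemma}\label{lem:remainder}
  Let $0<jr\le j_{2,1}$, and let $v=v_1+v_2$, where $v_\ell\in H_0^1(B_r)$ has degree $\ell$. Then
  \begin{align*}
    Q[v]\ge\frac{4j^2}{\pi}\,\frac{J_1(jr)}{r^4J_3(jr)}\,\Big|\int x_1v\Big|^2.
  \end{align*}
\end{lemma}
\begin{proof}
  By \eqref{eq:sector} we have $Q[v_2]\ge0$, and $v_2$ is orthogonal to $x_1$. Hence we may assume that $v=v_1$. In polar coordinates $(\rho,\varphi)$ define
  \begin{align*}
    w_0=\Big(J_1(j\rho)-\frac\rho rJ_1(jr)\Big)\cos\varphi\in H_0^1(B_r).
  \end{align*}
  Inside $B_r$ it satisfies
  \begin{align}\label{eq:w0}
    -\Delta w_0-j^2w_0=\frac{j^2J_1(jr)}{r}\,x_1,
  \end{align}
  and its moment equals
  \begin{align*}
    m_0=\int x_1w_0=\pi\Big(\frac{r^2J_2(jr)}{j}-\frac{r^3J_1(jr)}4\Big)=\frac{\pi r^3}{4}J_3(jr)>0.
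  \end{align*}
  Write $v=sw_0+w$ with $s=m_0^{-1}\int x_1v$. The function $w$ has degree $1$ and is orthogonal to $x_1$. Therefore it is orthogonal to all polynomials of degree less than $3$. Apply \eqref{eq:moment} on $B_r$ with $n=3$. Since $jr<j_{3,1}$, we get $Q[w]\ge0$. By \eqref{eq:w0} there is no cross term between $w_0$ and $w$, and
  \begin{align*}
    Q[v]=|s|^2Q[w_0]+Q[w]\ge|s|^2\,\frac{j^2J_1(jr)}{r}\,m_0.
  \end{align*}
  This is the claimed bound.
\end{proof}

Let $u\in H_0^1(\Omega)$ be real and nonzero, with $\int u=0$, and put $b=\int xu\,dx\in\R^2$. Apply Lemma \ref{lem:slice} with $n=1$. Differentiating \eqref{eq:split} at zero gives $G_\theta(0)=-i\,b\cdot\theta$. Then \eqref{eq:v} shows that
\begin{align*}
  \int x_1v_\theta=\frac{b\cdot\theta}{\sqrt\pi}.
\end{align*}
Note that the midpoint $c(\theta)$ has disappeared, because $u$ has mean zero. By \eqref{eq:average}, Lemma \ref{lem:remainder} and Lemma \ref{lem:bessel},
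\begin{align}
  Q[u]=\int_{S^1}Q[v_\theta]\,d\theta&\ge\frac{4j^2}{\pi^2}\int_{S^1}\frac{J_1(jr(\theta))}{r(\theta)^4J_3(jr(\theta))}(b\cdot\theta)^2\,d\theta\notag\\
  &\ge\frac{4j^2C}{\pi^2}\int_{S^1}(1-r(\theta))(b\cdot\theta)^2\,d\theta.\label{eq:trace}
\end{align}
The last expression is a quadratic form in $b$, and it has trace zero by \eqref{eq:cauchy}. Hence it is nonnegative on some line $L$ through the origin. The requirements $\int u=0$ and $b\in L$ are two linear conditions, so they can be met by a real combination $u$ of the first three eigenfunctions. For this function $Q[u]\ge0$, which proves $\lambda_3\ge j^2$.

Suppose $\lambda_3=j^2$, so that $Q[u]=0$. If $b=0$, we can use Lemma \ref{lem:slice} with $n=2$ instead. The first inequality in \eqref{eq:each} gives
\begin{align*}
  Q[u]\ge\int_{S^1}\Big(\frac{j_{2,1}^2}{r(\theta)^2}-j^2\Big)\|v_\theta\|_{L^2}^2\,d\theta.
\end{align*}
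The integrand is nonnegative. It is positive on a set of positive measure, since $r$ has mean value $1$. This contradiction shows that $b\ne0$. Equality in \eqref{eq:trace} and Lemma \ref{lem:bessel} now force $r\equiv1$. Thus $D=2$, and equality holds in \eqref{eq:main} with $n=1$ and $k=3$. By Theorem \ref{thm:diam} the convex hull of $\Omega$ is a disk.

\subsection{For long planar domains: $\lambda_3P^2>4\pi^2j_{1,1}^2$. Domain monotonicity.}
We keep $P=2\pi$, and assume that $D>2j_{2,1}/j$. Then
\begin{align*}
  s=\frac{D^2}{\pi^2}>\frac{4j_{2,1}^2}{\pi^2j^2}>0.72.
\end{align*}
Let $K$ be the closed convex hull of $\Omega$, and place a segment realizing its diameter horizontally. Suppose $K$ reaches heights $h_1$ above and $h_2$ below this segment. Then $K$ lies in a rectangle with sides $D$ and $W=h_1+h_2$. The upper and lower boundary arcs have lengths at least $\sqrt{D^2+4h_i^2}$, hence
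\begin{align*}
  2\pi\ge\sqrt{D^2+4h_1^2}+\sqrt{D^2+4h_2^2}\ge2\sqrt{D^2+W^2}.
\end{align*}
Therefore $s<1$ and $W^2\le\pi^2(1-s)$. The rectangle has eigenvalues $\pi^2(p^2/D^2+q^2/W^2)$ with integers $p,q\ge1$. All but two of them have $p\ge3$ or $q\ge2$. Domain monotonicity gives
\begin{align*}
  \lambda_3(\Omega)\ge\min\Big\{\frac9s+\frac1{1-s},\ \frac1s+\frac4{1-s}\Big\}.
\end{align*}
The first number is at least $16$ by the Cauchy-Schwarz inequality. The second exceeds $1+4/0.28>15$. Both are larger than $j^2$, and Theorem \ref{thm:per} is proved.

\begin{remark}\label{rem:length}
  Let $\Omega$ be a bounded planar open set with Lipschitz boundary. Replace each component by its convex hull, and line the hulls up so that they are disjoint and consecutive ones touch. This does not increase the eigenvalues or the total boundary length. In every direction, the width of the union is at most the sum of the widths of its parts. By Cauchy's formula the convex hull of the union has perimeter at most $|\partial\Omega|$. Hence $\lambda_3(\Omega)|\partial\Omega|^2\ge4\pi^2j_{1,1}^2$.
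\end{remark}

\subsection{For sums: the disk is not optimal when $m=25$. Perturbation of a nearly multiple eigenvalue.}\label{sec:sums}
The statement of Theorem \ref{thm:sums} for $m\le5$ follows from Theorem \ref{thm:diam}. For $m=25$ we exploit the very small gap between $j_{4,2}^2$ and $j_{7,1}^2$. A threefold perturbation couples these modes and pushes the lower pair down.

For small $\varepsilon$, let $\Omega_\varepsilon$ be the smooth convex domain with support function $1+\varepsilon\cos3\varphi$. It has constant width $2$, hence diameter $2$. Its boundary in polar coordinates is
\begin{align*}
  \rho=1+\varepsilon\cos3\varphi-\tfrac92\varepsilon^2\sin^23\varphi+O(\varepsilon^3).
\end{align*}
Fix a row of Table \ref{tab:disk}, with angular degree $\ell$ and eigenvalue $z^2$. Let $Y(\varphi)$ be $\cos\ell\varphi$ or, if $\ell\ge1$, $\sin\ell\varphi$. We look for a solution of $\Delta u+\kappa^2u=0$ of the form
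\begin{align*}
  u=J_\ell(\kappa\rho)Y+\varepsilon u_1+\varepsilon^2u_2,\qquad\kappa=z(1+\delta_Y\varepsilon^2),
\end{align*}
that is $O(\varepsilon^3)$ on $\partial\Omega_\varepsilon$. Here $u_1$ and $u_2$ are finite combinations of the functions $J_p(\kappa\rho)e^{ip\varphi}$ with $|p|\ne\ell$. Bessel's equation gives $z^2J_\ell''(z)=-zJ_\ell'(z)$. The terms of orders $\varepsilon$ and $\varepsilon^2$ therefore vanish if, at $\rho=1$ and $\kappa=z$,
\begin{align*}
  zJ_\ell'(z)\cos3\varphi\;Y+u_1&=0,\\
  zJ_\ell'(z)\big(\delta_Y-\tfrac92\sin^23\varphi-\tfrac12\cos^23\varphi\big)Y+\cos3\varphi\;\partial_\rho u_1+u_2&=0.
\end{align*}
The eigenvalues in different rows of the table are distinct, so $J_p(z)\ne0$ for $|p|\ne\ell$. Also $|\ell\pm3|\ne\ell$. Hence the first equation determines $u_1$. The $Y$-component of the second equation determines $\delta_Y$, and its other components determine $u_2$. The function $u$ has the same parity in $\varphi$ as $Y$.

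Subtracting a function of size $O(\varepsilon^3)$ in $C^2$, with the same parity, we can make $u$ vanish on $\partial\Omega_\varepsilon$. By the spectral theorem $\Omega_\varepsilon$ has an eigenvalue $\kappa^2+O(\varepsilon^3)$ with an eigenfunction of that parity. The eigenvalues in Table \ref{tab:disk} are simple within each parity class, and eigenvalues depend continuously on $\varepsilon$. So this construction accounts for the first $25$ eigenvalues of $\Omega_\varepsilon$.

We only need the mean value $\delta$ of $\delta_Y$ over the admissible choices of $Y$. Being a normalized trace, it can be found by putting $Y=e^{i\ell\varphi}$ and reading off the coefficient of $e^{i\ell\varphi}$. This gives
\begin{align*}
  \delta=\frac52+\frac14\left(\frac{zJ_{\ell+3}'(z)}{J_{\ell+3}(z)}+\frac{zJ_{\ell-3}'(z)}{J_{\ell-3}(z)}\right).
\end{align*}
Since $J_\ell(z)=0$, the recurrence relations yield
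\begin{align*}
  \frac{zJ_{\ell+3}'(z)}{J_{\ell+3}(z)}=\frac{2(\ell+1)z^2}{4(\ell+1)(\ell+2)-z^2}-(\ell+3).
\end{align*}
The other quotient is obtained by replacing $\ell$ with $-\ell$. Therefore
\begin{align}\label{eq:delta}
  \delta=1+\frac{z^2}2\left(\frac{\ell+1}{4(\ell+1)(\ell+2)-z^2}+\frac{\ell-1}{z^2-4(\ell-1)(\ell-2)}\right).
\end{align}
The values are listed in Table \ref{tab:disk}. Writing $\delta_k$ for the value in the row containing $k$, we have
\begin{align*}
  \sum_{k=1}^{25}\lambda_k(\Omega_\varepsilon)=\sum_{k=1}^{25}\lambda_k(B_1)+2\varepsilon^2\sum_{k=1}^{25}\lambda_k(B_1)\delta_k+O(\varepsilon^3).
\end{align*}
Thirteen of the $\delta_k$ are positive. Each of them is below $17$ and belongs to an eigenvalue below $100$. Hence
\begin{align*}
  \sum_{k=1}^{25}\lambda_k(B_1)\delta_k<13\cdot100\cdot17-2\cdot122\cdot123<0.
\end{align*}
For small $\varepsilon\ne0$ the domain $\Omega_\varepsilon$ has a smaller sum than the disk of the same diameter. This proves Theorem \ref{thm:sums}.

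\section{Proof of Corollary \ref{cor:ops}}
Rescale so that $D=2$. Let $\mathcal G$ be the class of even entire functions $G$ for which there is $a<1$ such that
\begin{align*}
  |G(t)|\le C_p(1+|t|)^{-p}e^{a|\im t|}\qquad\text{for every }p.
\end{align*}
Define
\begin{align*}
  R_\ell[G]=\frac{\int_0^\infty t^{2\alpha+2\ell+d-1}|G|^2\,dt}{\int_0^\infty t^{2\beta+2\ell+d-1}|G|^2\,dt},\qquad\Gamma_\ell=\inf_{G\in\mathcal G\setminus\{0\}}R_\ell[G].
\end{align*}
These numbers will replace $\gamma_\ell$.

First we check that $\Gamma_\ell\le\Gamma_{\ell+1}$. Given $G$, choose $\kappa>0$ with $\kappa^{2(\alpha-\beta)}=R_{\ell+1}[G]$, and let $\phi(t)=t^{2\alpha}-\kappa^{2(\alpha-\beta)}t^{2\beta}$. The sign of $\phi(t)$ is that of $t-\kappa$, so $\phi(t)\le\phi(t)t^2/\kappa^2$. Hence
\begin{align*}
  \int_0^\infty\phi(t)\,t^{2\ell+d-1}|G|^2\,dt\le\kappa^{-2}\int_0^\infty\phi(t)\,t^{2\ell+d+1}|G|^2\,dt=0,
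\end{align*}
which means that $R_\ell[G]\le R_{\ell+1}[G]$.

Now let $u\in C_c^\infty(\Omega)$ be orthogonal to polynomials of degree less than $n$. The support of $u$ is a compact subset of the open set $\Omega$, so $|x\cdot\theta-c(\theta)|$ is bounded on it by some $a<1$. Therefore the functions $G_\theta$ and $H_\theta$ from Lemma \ref{lem:slice} belong to $\mathcal G$. Use \eqref{eq:average} with $\phi(t)=t^{2\alpha}$ and $\phi(t)=t^{2\beta}$ to get
\begin{align*}
  \int|\xi|^{2\alpha}|\hat u|^2\,d\xi\ge\min\{\Gamma_n,\Gamma_{n+1}\}\int|\xi|^{2\beta}|\hat u|^2\,d\xi=\Gamma_n\int|\xi|^{2\beta}|\hat u|^2\,d\xi.
\end{align*}
Hence $\lambda_k^{\alpha,\beta}(\Omega)\ge\Gamma_n$ whenever $k>N_n$.

It remains to bound the eigenvalues of the unit ball from above. For each $\ell\le n$ choose $G_\ell\in\mathcal G$ with $R_\ell[G_\ell]\le\Gamma_\ell+\varepsilon$. Let $Y$ be any homogeneous harmonic polynomial of degree $\ell$. As in the proof of Lemma \ref{lem:slice}, $Y(\xi)G_\ell(|\xi|)$ is the Fourier transform of a function in $C_c^\infty(B_1)$. Orthogonal spherical harmonics give functions that are orthogonal for both quadratic forms. The quotient defining $\lambda_k^{\alpha,\beta}$ is thus at most $\Gamma_n+\varepsilon$ on the span of all these functions. For $n=0,1,2$ this span has dimension $1$, $d+1$ and $d(d+3)/2$, respectively. Since $N_0=0$, $N_1=1$ and $N_2=d+1$, the ball attains our lower bound for every $k\le d(d+3)/2$.

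\begin{remark}
  The proof also identifies the low eigenvalues of the unit ball by their symmetry. For all $\alpha>\beta\ge0$ the first one is $\Gamma_0$, the next $d$ equal $\Gamma_1$, and the following $(d-1)(d+2)/2$ equal $\Gamma_2$. In particular the second eigenvalue belongs to an antisymmetric mode. For the fractional Laplacian this was conjectured by Ba\~nuelos and Kulczycki, and proved by Fall, Feulefack, Temgoua and Weth \cite{FFTW21}.
\end{remark}

\begin{remark}
  The bound \eqref{eq:main} is not attained by the disk for $n=6$, because $j_{1,3}>j_{6,1}$. To reach the indices in \eqref{eq:six} one would have to leave some low moments of $u$ unconstrained. The higher moments taken about the midpoint $c(\theta)$ are then no longer polynomials in $\theta$, and our counting of conditions breaks down.
\end{remark}

\end{document}
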